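\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\begin{document}

\title{THE OPTIMAL LENGTH OF SHORTCUTS FOR A TRAVELING SALESMAN PATH IN THE HEISENBERG GROUP AND IN EUCLIDEAN SPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every rectifiable curve $\Gamma$ in the Heisenberg group lies in a curve, longer by a factor $O(\epsilon^{-3/2})$, inside which any two points of $\Gamma$ are joined by a path of length at most $1+\epsilon$ times their distance. The exponent $3/2$ is optimal. In $\R^n$, $n\geq3$, the same construction gives the factor $O(\epsilon^{-n/2})$. This matches a lower bound of Bhore and T\'oth and so determines the optimal lightness of Euclidean Steiner spanners in every dimension.
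\end{abstract}

\maketitle

\section{Introduction}

Let $\H$ be the Heisenberg group with its Carnot--Carath\'eodory distance $d$, and let $X$ be $\H$ or a Euclidean space. We call $N\subset X$ an \emph{$\epsilon$-network} for $E\subset X$ if any two points $x,y\in E$ are joined by a path in $N$ of length at most $(1+\epsilon)d(x,y)$.

Traveling salesman theorems decide when a set of sites can be visited by a curve of finite length. After stating their sufficient condition in $\H$, Li and Schul \cite{LS2} raise the further question of connecting the sites so that travel between them is efficient. We answer this question and determine the cost of efficiency.

\begin{maintheorem}\label{t:A}
Let $X=\R^n$ with $n\geq 3$, or let $X=\H$ and $n=3$. There is a constant $C=C(X)$ such that for every rectifiable curve $\Gamma\subset X$ and every $\epsilon\in(0,1)$ there is a rectifiable curve $\Gamma_\epsilon\supset\Gamma$ which is an $\epsilon$-network for $\Gamma$ and satisfies
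\begin{equation}\label{e:main}
\cH^1(\Gamma_\epsilon)\leq C\epsilon^{-n/2}\,\cH^1(\Gamma).
\end{equation}
Every finite set $E\subset\Gamma$ has an $\epsilon$-network consisting of finitely many geodesic segments whose total length obeys the same bound.
\end{maintheorem}

\begin{maintheorem}\label{t:B}
For every $\zeta>0$ there is $c_\zeta>0$ with the following property. For every $\epsilon\in(0,1)$ there are a rectifiable curve $\Gamma\subset\H$ and a finite set $E\subset\Gamma$ such that every $\epsilon$-network $N$ for $E$ satisfies
\[
\cH^1(N)\geq c_\zeta\,\epsilon^{-3/2+\zeta}\,\cH^1(\Gamma)>0.
\]
\end{maintheorem}

Thus the exponent in $\H$ is half the topological dimension, and the Hausdorff dimension $4$ plays no role in it. Theorem \ref{t:A} combines with the traveling salesman theorems of \cite{FFP,LS2,Li}. For instance, by \cite{LS2}, for each $r<4$ every $E\subset\H$ has an $\epsilon$-network of length at most
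\[
C_r\,\epsilon^{-3/2}\Big(\diam E+\int_\H\int_0^\infty\beta_{E,\H}(B(x,t))^r\,\frac{dt}{t^4}\,d\cH^4(x)\Big).
\]

For a finite set $E\subset\R^n$, an $\epsilon$-network made of segments is known as a Steiner $(1+\epsilon)$-spanner. Its \emph{lightness} is its length divided by the length of a minimum spanning tree of $E$. Bhore and T\'oth \cite{BT} proved that lightness $c\,\epsilon^{-n/2}$ is sometimes necessary, and that lightness $C\epsilon^{-1}$ suffices when $n=2$. For $n\geq3$ the best upper bound known to us is that of Le and Solomon \cite{LeS2}, which is $\epsilon^{-(n+1)/2}$ times a power of $\log(1/\epsilon)$. Taking $\Gamma$ to be a minimum spanning tree in Theorem \ref{t:A} closes the gap.

\begin{maintheorem}\label{t:C}
For every $n\geq2$, the optimal worst-case lightness of Steiner $(1+\epsilon)$-spanners in $\R^n$ is comparable to $\epsilon^{-n/2}$, with constants depending only on $n$.
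\end{maintheorem}

Shortcuts for planar curves go back to Jones \cite{Jones} and to Kenyon and Kenyon \cite{KK}. Azzam and Schul \cite{AS} showed that a rectifiable curve in $\R^n$ lies in a quasiconvex curve of comparable length. Their theorem serves all points of the larger curve, with a large constant in place of $1+\epsilon$. Ours serves only the points of $\Gamma$. If all vertices of the network must belong to $E$, the optimal exponent in $\R^n$ is $n$ \cite{LeS1}. In any doubling geodesic space, Gottlieb \cite{Go} and Borradaile, Le and Wulff-Nilsen \cite{BLW} give \eqref{e:main} with an unspecified exponent depending on the doubling constant. As far as we know, that was the only bound available in $\H$.

Put $w=\sqrt\epsilon$. A nearly shortest path between points at distance $t$ may stray from the geodesic by $wt$. At this resolution $\Gamma$ has about $\cH^1(\Gamma)/(wt)$ points, and $w^{1-n}$ geodesics leave each of them. So serving a single scale costs $w^{-n}\cH^1(\Gamma)$, which is already the whole budget in \eqref{e:main}. The difficulty is to serve all scales for the price of one. Where $\Gamma$ is sparse, we use the necessary half of the traveling salesman theorem together with a stopping time, in the spirit of \cite{Jones,KK,AS}. Where $\Gamma$ is dense, we count geodesics by means of an $(n-1)$-dimensional content and prove a packing estimate for that content. The ramps leading from $\Gamma$ onto the network are a form of Solomon's Steiner shallow-light trees \cite{So}, which are also used in \cite{BT}.

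For the lower bound we place sites on two parallel plates, as in \cite{LeS1,BT}. In $\R^n$ a point of the network and its tangent determine which pair of sites uses it. In $\H$ this fails, because geodesics of different curvature can be tangent. There are $w^{-4}$ pairs of sites, but a plane between the plates carries only $w^{-3}$ distinguishable positions and tangents. We must show that tangent paths cannot share much length. This is a tangency problem reminiscent of Wolff's \cite{Wo}, and we solve it by applying Christ's method of refinements \cite{Ch} at several scales. We do not know whether Theorem \ref{t:B} holds with $\zeta=0$.

Section 2 collects notation and the results we quote. Section 3 contains the packing lemmas, and Section 4 builds the network in one ball. Theorem \ref{t:A} is proved in Section 5 and Theorem \ref{t:B} in Section 6.

\section{Preliminaries}

Through Section 5, $X$ and $n$ are as in Theorem \ref{t:A}, and all constants depend only on $X$. We fix a rectifiable curve $\Gamma$ with $\ell=\cH^1(\Gamma)>0$, and a parameter $w>0$ smaller than a suitable constant.

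We write $\H=\mathbb{C}\times\R$ with $(h,z)(h',z')=(h+h',z+z'+\frac12\operatorname{Im}\bar hh')$, and $\pi(h,z)=h$. Horizontal paths are those annihilated by $\vartheta=dz-\frac12\operatorname{Im}(\bar h\,dh)$, and their length is that of their projection. Let $\rho_t$ be the distance of the Riemannian metric $|dh|^2+t^{-2}\vartheta^2$. In $\R^n$ we let $\pi$ be the identity and $\rho_t=d$. Then
\[
|\pi x-\pi y|\leq\rho_t(x,y)\leq d(x,y),\qquad \rho_t\leq\rho_s\leq\tfrac ts\rho_t\quad(s\leq t),
\]
and $d\lesssim\sqrt{t\rho_t}$ when $\rho_t\leq t$. Balls are $d$-balls unless we say otherwise. To \emph{normalize at scale $t$} is to apply a left translation and the dilation by $1/t$. This turns $\rho_t/t$ into $\rho_1$, which on bounded sets is comparable to the Euclidean distance.

We recall the geodesics of $\H$ (see \cite{Mo}). They are the horizontal curves, defined for all times $\tau$, whose projection has velocity $e^{i\kappa\tau}v$ with $|v|=1$ and $\kappa\in\R$. The \emph{datum} of a geodesic at a point $x$ is $(x,v,\kappa)$. In $\R^n$ geodesics are lines and $\kappa=0$. In both cases the \emph{directions} $(v,\kappa)$ form a manifold of dimension $n-1$. Two data are \emph{$u$-close at scale $s$} if
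\[
\rho_s(x,x')\leq us,\qquad |v-v'|\leq u,\qquad s|\kappa-\kappa'|\leq u.
\]

An arc of length $\tau$ has \emph{turning} $\phi=\kappa\tau$, and the shortest paths are the arcs with $|\phi|\leq2\pi$. If the arc starts at the origin of $\H$, it ends at
\[
h=\tau\,\frac{\sin(\phi/2)}{\phi/2}\,e^{i\phi/2}v,\qquad z=\tau^2\,\frac{\phi-\sin\phi}{2\phi^2}.
\]
The map $(\tau,\phi)\mapsto(|h|,z)$ is injective for $\tau>0$, $|\phi|\leq2\pi$. Its Jacobian is a constant multiple of $\tau^2(\sin\alpha-\alpha\cos\alpha)/\alpha^3$ with $\alpha=\phi/2$, so it does not vanish there. This gives the following fact, for points in a bounded set.

\begin{itemize}
\item[(G)] Suppose $d(x,y)\approx1$ and $|\pi x-\pi y|\geq\eta$. Then $d$ is smooth near $(x,y)$, the shortest path is unique, and $2\pi-|\phi|\gtrsim\eta$. Moving $x$ and $y$ by $r\leq c\eta$ in $\rho_1$ changes its datum by $O(r/\eta)$.
\end{itemize}
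We may take $\eta\approx1$ if $|\phi|\leq3\pi/2$, and always in $\R^n$.

\begin{lemma}\label{l:three}
Let $\tau_1<\tau_2<\tau_3$ with $\tau_2-\tau_1\approx\tau_3-\tau_2\approx s$, and let $\gamma$ be a geodesic with turning at most $3\pi/2$ in absolute value on $[\tau_1,\tau_3]$. If $u$ is small and $\rho_s(x_i,\gamma(\tau_i))\lesssim us$ for $i=1,2,3$, then
\[
d(x_1,x_2)+d(x_2,x_3)-d(x_1,x_3)\lesssim u^2s.
\]
\end{lemma}

\begin{proof}
Normalize at scale $s$. The left side is nonnegative, vanishes when $x_i=\gamma(\tau_i)$, and is smooth near that configuration by (G). These configurations range over a compact set, so Taylor's theorem applies uniformly.
\end{proof}

A \emph{scale} is a power of two $t\leq\diam\Gamma$. Fix maximal $t$-separated sets $\Delta_t\subset\Gamma$ with $\Delta_t\subset\Delta_{t/2}$. Let $\cB$ be the family of balls $B=B(z_B,20t_B)$, where $t_B$ is a scale and $z_B\in\Delta_{t_B}$. Since $\Gamma$ is connected,
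\begin{equation}\label{e:conn}
d(x,\cdot)\text{ maps }\Gamma\cap B(x,r)\text{ onto }[0,r]\qquad(x\in\Gamma,\ r\leq\tfrac12\diam\Gamma).
\end{equation}
In particular $t\,\#\Delta_t\lesssim\ell$. For $B\in\cB$ of scale $t$ put
\[
b(B)=\inf_L\sup_{x\in\Gamma\cap B}\frac{\rho_t(x,L)}{t},
\]
where $L$ ranges over lines in $\R^n$ or horizontal lines in $\H$. Note that $b(B)\lesssim1$.

\begin{theorem}[Jones, Okikiolu, Li]\label{t:tst}
We have $\sum_{B\in\cB}b(B)^2t_B\lesssim\ell$.
\end{theorem}

In $\R^n$ this is due to Jones \cite{Jones} and Okikiolu \cite{Ok}. In $\H$, the number $b^2$ is comparable to the fourth power of Li's stratified $\beta$-number. The statement is then the discrete form of \cite[Theorem 1.5(1) and Proposition 1.6]{Li}, which refines \cite{LS1}.

\begin{theorem}[Gottlieb \cite{Go}]\label{t:go}
Every finite subset $F$ of a doubling metric space carries a graph, with edges weighted by distance, in which distances increase by a factor at most $2$. Its total weight is at most $C$ times that of a minimum spanning tree of $F$, where $C$ depends only on the doubling constant.
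\end{theorem}

We realize the edges by geodesic segments. If $F\subset\Gamma$, their total length is $O(\ell)$.

\section{Lemmas: Packing of balls}

Call $B\in\cB$ of scale $t$ a \emph{gap ball} if the following holds. There are $p,q\in\Gamma\cap B(z_B,3t)$, a function $\xi(x)=\langle\pi x,v\rangle$ with $|v|=1$, and an interval $J$ of length $t/100$ between $\xi(p)$ and $\xi(q)$, such that $\xi(\Gamma\cap B)$ misses $J$.

\begin{lemma}\label{l:gap}
The sum of $t_B$ over all gap balls is $O(\ell)$.
\end{lemma}

\begin{proof}
Take finitely many gap balls and apply Theorem \ref{t:go} to the set of all their points $p,q$. For each ball, the path from $p$ to $q$ in the graph has length at most $12t$, so it stays in $B(z_B,15t)$. It contains an arc of length at least $t/300$ on which $\xi$ lies in the middle third of $J$. The distance from any point of this arc to $\Gamma$ is between $t/300$ and $12t$. Hence these arcs have bounded overlap.
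\end{proof}

For $B\in\cB$ of scale $t$ and $0<u\leq\theta\leq1$, define
\[
m(B;u,\theta)=\inf\sum_i(r_i/t)^{n-1},
\]
where the infimum is over covers of $\Gamma\cap2B$ by balls with radii $r_i\in[ut,\theta t]$. Write $m(B;u)=m(B;u,1)$, so that $u^{n-1}\leq m(B;u)\lesssim1$.

\begin{lemma}\label{l:pack}
There is a constant $C_1$ such that if $u\leq\theta\leq1/2$ and $\mu\geq C_1\theta^{n-2}$, then
\[
\sum_{B:\ m(B;u,\theta)\geq\mu}t_B\lesssim\mu^{-1}u^{n-2}\log(1/\theta)\,\ell.
\]
\end{lemma}

\begin{proof}
Take finitely many such balls. Split them into $O(\log(1/\theta))$ families, in each of which distinct scales differ by a factor at least $1000/\theta$. Fix one family, and let $S$ be the sum of its scales $t_B$. All balls $B,B'$ below belong to this family.

The \emph{parent scale} of $B'$ is the least $t>t_{B'}$, if there is one, such that some ball of scale $t$ has its center within $50t$ of $z_{B'}$. We call $B'$ a \emph{child} of each such ball. A ball is the child of $O(1)$ balls. Let $\Gamma_B$ be the set of points of $\Gamma\cap B(z_B,45t_B)$ that lie in no ball $B(z_{B'},45t_{B'})$ with $t_{B'}<t_B$. These sets have bounded overlap.

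Fix $B$, of scale $t$. We claim that each $x\in\Gamma\cap B(z_B,45t)\setminus\Gamma_B$ lies in $B(z_{B'},100t_{B'})$ for some child $B'$ of $B$. Start from a ball $B'$ with $t_{B'}<t$ and $d(x,z_{B'})\leq45t_{B'}$, and pass to parents as long as the scale remains below $t$. The scales grow geometrically, so $d(x,z_{B'})\leq100t_{B'}$ throughout. Therefore $d(z_{B'},z_B)\leq50t$, and the parent scale of $B'$ is at most $t$. So the process ends at a child of $B$.

Call a child $B'$ large if $t_{B'}\geq ut$, and small otherwise. Cover $\Gamma\cap2B$ by the balls $B(z_{B'},200t_{B'})$ for the large children, together with balls $B(x_i,ut)$ centered at a maximal $ut$-separated subset of what remains. The sets $\Gamma\cap B(x_i,ut/3)$ are disjoint. By the claim they are covered by $\Gamma_B$ and the balls $B(z_{B'},100t_{B'})$ for the small children. Each of the latter balls meets $O(1)$ of these sets. By \eqref{e:conn},
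\[
ut\,\#\{x_i\}\lesssim\cH^1(\Gamma_B)+\sum_{\text{small}}t_{B'}.
\]
Our cover is admissible for $m(B;u,\theta)$. Since $u\leq\theta$, it gives
\[
\mu t\lesssim\theta^{n-2}\sum_{\text{children}}t_{B'}+u^{n-2}\cH^1(\Gamma_B).
\]
Summing over $B$ yields $\mu S\lesssim\theta^{n-2}S+u^{n-2}\ell$. If $C_1$ is large, the first term on the right can be absorbed.
\end{proof}

We use the lemma in two ways. First, choose $\theta^{n-2}=\mu/C_2$ for a large constant $C_2$. Since $m(B;u)\leq m(B;u,\theta)$, we get
\begin{equation}\label{e:pack1}
\sum_{B:\ m(B;u)\geq\mu}t_B\lesssim(1+|\log\mu|)\,\mu^{-1}u^{n-2}\ell\qquad\text{whenever }\mu\geq C_2u^{n-2}.
\end{equation}

Second, let $D(B)$ be $w^3$ times the least number of balls of radius $w^3t_B$ needed to cover $\Gamma\cap2B$. Call $B$ \emph{dense} if $D(B)\geq C_1$. We have $D(B)=w^{-3(n-2)}m(B;w^3,w^3)$, and $D(B)\lesssim w^{-C}$ by doubling. Applying the lemma with $u=\theta=w^3$ to each dyadic range of $D(B)$ gives
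\begin{equation}\label{e:pack2}
\sum_{B\text{ dense}}t_BD(B)\lesssim\ell\log^2(1/w).
\end{equation}
By \eqref{e:conn} and doubling, for $w^3t_B\leq r\leq t_B$ the set $\Gamma\cap B$ can be covered by $O(D(B)t_B/r)$ balls of radius $r$.

\section{Main proposition}

Let $K$ be the least integer with $2^{-K}\leq w^2$. For $0\leq k\leq K$ put $u_k=2^{k/4}w$. Then $u_k\lesssim w^{1/2}$.

\begin{proposition}\label{p:main}
Let $B\in\cB$ have scale $t$, and put $s_k=2^{-k}t$. For each $0\leq k<K$ there is a family of $n_k(B)$ geodesic segments, each of length $O(s_k)$, with the following property. If $x,y\in\Gamma\cap B$ and $t/2\leq d(x,y)\leq2t$, then there are points of $\Gamma$ within $O(w^2t)$ of $x$ and of $y$ which are joined, in the union of all the segments, by a path of length at most $d(x,y)+Cw^2t$. Moreover,
\begin{align}
s_kn_k(B)&\lesssim tD(B)\,u_k^{-n}\,(u_k+b(B))^{n-1},\label{e:flat}\\
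n_k(B)&\lesssim u_k^{2-2n}\sum_{B':\ t_{B'}=s_k,\ z_{B'}\in2B}m(B';u_k),\label{e:linear}\\
n_k(B)&\lesssim2^{Ck}\,w^{2-2n}\,m(B;w)^{11/10}.\label{e:pair}
\end{align}
\end{proposition}

\begin{proof}
Normalize so that $t=1$ and $z_B=0$.

\emph{Step 1: Portals.} A \emph{wall} of scale $s$ is a set $\{\pi_i=c_0sj\}$, where $j\in\Z$ and $\pi_i$ is a real coordinate of $\pi$. Choose $c_0$ small. Then, in every time interval of length $s/100$, a geodesic with $|\kappa|\leq20/s$ crosses some wall of scale $s$ with $|\dot\pi_i|\geq1/(2\sqrt n)$. To see this, use the largest coordinate of its velocity. We call such a crossing \emph{steep}.

In each wall of scale $s_k$ fix a maximal $u_ks_k$-separated set for $\rho_{s_k}$. Its points are the \emph{portals} of level $k$. A $\rho_{s_k}$-ball of radius $O(u_ks_k)$ contains $O(1)$ of them.

\emph{Step 2: Hubs.} Put $m=m(B;w)$ and $\eta=m^{1/5}$, and let $c_1$ be a small constant. Fix $x,y$ as in the statement and a shortest path between them. Call the pair \emph{vertical} if
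\[
X=\H,\qquad \eta\leq c_1,\qquad |\pi x-\pi y|<\eta.
\]
If the pair is not vertical, let $\gamma$ be the chosen path and let $y'=y$.

If it is vertical, the turning of the path is near $\pm2\pi$, so the path projects to an arc of a circle of radius $\approx1$. Put $\delta=w/\sqrt\eta$, which is small because $m\geq w^2$. Let $W\subset\mathbb{C}$ be the grid of points whose real or imaginary part lies in $\delta\Z$. Let $R_\alpha$ be the rotation by the angle $\alpha$ about the vertical line through $x$. It is an isometry fixing $x$. For some $|\alpha_0|\lesssim\delta$, the rotation $R_{\alpha_0}$ moves the center of the circle onto $W$. Let $\gamma$ be the rotated path and let $y'=R_{\alpha_0}y$. Then $d(x,y')=d(x,y)$ and $\rho_1(y,y')\lesssim\eta\delta\leq w$.

In both cases, let $z$ be a steep crossing of $\gamma$ with a wall of scale $1$, within time $1/100$ of the midpoint. Let $p$ be a portal of level $0$ in that wall with $\rho_1(p,z)\leq w$. We claim that
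\begin{equation}\label{e:hub}
d(x,p)+d(p,y)\leq d(x,y)+Cw^2.
\end{equation}
Both halves of $\gamma$ turn by at most $1.04\pi$. So by (G) the function $F(p,y)=d(x,p)+d(p,y)$ is smooth near $(z,y')$. Since $z$ minimizes $F(\cdot,y')$, the gradient of $F(\cdot,y)$ at $z$ is $O(w)$. Hence $F(p,y)\leq F(z,y)+Cw^2$, which settles the non-vertical case.

In the vertical case, the function $f(\alpha)=F(z,R_\alpha y)$ satisfies $f\geq d(x,y)=f(\alpha_0)$. The curve $\alpha\mapsto R_\alpha y$ has first and second derivatives $O(\eta)$, so $|f''|\lesssim\eta$. Therefore $F(z,y)=f(0)\leq d(x,y)+C\eta\delta^2$, and $\eta\delta^2=w^2$. This proves \eqref{e:hub}.

We call the shortest paths from $x$ to $p$ and from $y$ to $p$ the \emph{legs} of the pair. By (G), their initial data are $O(w)$-close at scale $1$ to those of $\gamma$ and of the reversal of $\gamma$. Their lengths lie in $[1/5,11/10]$, and they turn by at most $3\pi/2$.

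\emph{Step 3: Ramps.} Consider a leg from $x$ to $p_0=p$. For $1\leq k\leq K$, choose a steep crossing of the leg with a wall of scale $s_k$, at a time in $[s_k/8,s_k/8+s_k/100]$. Let $p_k$ be a portal of level $k$ in that wall within $\rho_{s_k}$-distance $u_ks_k$ of the crossing. The $k$-th family consists of shortest paths $[p_k,p_{k+1}]$, one for each pair of portals that arises in this way.

By Lemma \ref{l:three},
\[
d(x,p_{k+1})+d(p_{k+1},p_k)-d(x,p_k)\lesssim u_k^2s_k=2^{-k/2}w^2.
\]
Summing over $k$ gives $\sum_kd(p_k,p_{k+1})\leq d(x,p)+Cw^2$. Also $d(x,p_K)\lesssim s_K\leq w^2$. Join each portal $p_K$ that occurs to one point of $\Gamma$ at distance $O(s_K)$, and add these segments to the last family. This at most doubles its cardinality. Together with \eqref{e:hub}, this proves the statement about paths.

\emph{Step 4: Counting.} We say that the legs are \emph{covered at level $k$} by a set of data if each leg, after its base point is slid along its geodesic by a time $O(s_k)$, is $O(u_k)$-close at scale $s_k$ to one of these data.

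Fix one such datum, with geodesic $\sigma$, and consider a leg that it covers. The portals $p_k$ and $p_{k+1}$ lie near crossings of the leg with walls, at which $|\dot\pi_i|\gtrsim1$. This is also true of $p_0$, by Step 2. Such crossings are stable under small perturbations. So $p_k$ and $p_{k+1}$ are within $\rho_{s_k}$-distance $O(u_ks_k)$ of crossings of $\sigma$ of the same kind, at times $O(s_k)$. There are $O(1)$ of those. Hence $n_k(B)$ is at most a constant times the number of data in any cover at level $k$. It remains to find covers.

To prove \eqref{e:flat}, cover $\Gamma\cap B$ by $O(D(B)/(u_ks_k))$ balls of radius $u_ks_k\geq w^3$. If $b(B)$ is small, no pair is vertical. In that case (G) shows that the initial direction of every leg is within $O(b(B)+w)$ of one of the two directions of the best line. So $O((1+b(B)/u_k)^{n-1})$ directions suffice for each ball. If $b(B)$ is not small, this bound is trivial.

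To prove \eqref{e:linear}, consider the legs that start in a ball $B(q,r)$ with $u_ks_k\leq r\leq s_k$. After a bounded subdivision we may assume $r\leq cs_k$. Slide each leg by a time $O(r)$ to the hyperplane $\{\pi_i=\pi_i(q)\}$, where $i$ is the largest coordinate of its velocity. At precision $u_k$ there are then $O((r/(u_ks_k))^{n-1})$ positions and $O(u_k^{1-n})$ directions. The balls $B'$ in \eqref{e:linear} cover $\Gamma\cap B$. Summing over a nearly optimal cover for each $m(B';u_k)$ gives \eqref{e:linear}.

For \eqref{e:pair} we first cover the legs at level $0$ by $O(w^{2-2n}m^{11/10})$ data. Take a cover of $\Gamma\cap2B$ by balls of radii $r_i\in[w,1]$ with $\sum r_i^{n-1}\leq2m$. If $\eta>c_1$, the preceding paragraph already gives the bound. So assume $\eta\leq c_1$. Then all $r_i$ are small, and in $\H$ they are much smaller than $\eta$.

Consider the non-vertical pairs with $x$ in the $i$-th ball and $y$ in the $j$-th. Slide both ends of $\gamma$ to hyperplanes through the centers of these balls, as above. In $\H$ the new arc is still a shortest path, by (G). If its ends are known to precision $w\eta$, then its datum is known to precision $O(w)$. So these pairs need $O(r_i^2r_j^2(w\eta)^{-4})$ data. The total is $O(w^{-4}\eta^{-4}m^2)=O(w^{-4}m^{6/5})$. In $\R^n$ precision $w$ suffices, and the total is $O(w^{2-2n}m^2)$.

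For a vertical pair, each leg projects to a circle of radius $\approx1$ whose center $\pi x+iv/\kappa$ is within $O(w)$ of $W$. Sliding does not change the center. For a fixed position, the map $(v,\kappa)\mapsto iv/\kappa$ is two-to-one and locally bi-Lipschitz in this range. So only $O(w^{-2}\cdot w/\delta)=O(w^{-2}\sqrt\eta)$ directions occur for each position. The count used for \eqref{e:linear} now gives $O(w^{-4}m\sqrt\eta)=O(w^{-4}m^{11/10})$ data.

Finally, let a leg be covered at level $0$ by a datum with geodesic $\sigma$. After sliding by a time at most $s_k$, it is $O(w)$-close at scale $1$ to the datum of $\sigma$ at one of $O(2^k)$ times in $s_k\Z$. Each of these $O(w)$-neighborhoods is covered by $O(2^{Ck})$ sets of data that are mutually $w$-close at scale $s_k$. Since $w\leq u_k$, this proves \eqref{e:pair}.
\end{proof}

\section{The construction and its length}

Let $E\subset\Gamma$ be finite. Fix a scale $t_*$ smaller than half the least distance between points of $E$. We \emph{mark} some balls of $\cB$ of scale at least $t_*$, proceeding from small scales to large ones.

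A ball $R\in\cB$ is \emph{protected at scale $t>t_R$} if some marked ball of scale $t$ has its center within $6t$ of $z_R$. For $B\in\cB$, let $e(B)$ be the sum of $b(R)^2t_R$ over all $R$ such that $t_*\leq t_R<t_B$, $d(z_R,z_B)\leq6t_B$, and $R$ is not protected at any scale strictly between $t_R$ and $t_B$. We mark $B$ if at least one of the following holds:
\[
t_B=t_*,\qquad B\text{ is a gap ball},\qquad B\text{ is dense},\qquad b(B)>w,\qquad e(B)>w^2t_B.
\]
If $R$ contributes to $e(B)$ and $B$ is marked, then $R$ is protected at scale $t_B$. So $R$ contributes to marked balls of only one scale, and Theorem \ref{t:tst} gives
\begin{equation}\label{e:marks}
\sum_{B\text{ marked}}e(B)\lesssim\ell.
\end{equation}

Call a pair $p,q\in\Gamma$ \emph{served} if some marked ball $B$ contains $p$ and $q$ and satisfies $t_B/2\leq d(p,q)\leq2t_B$.

\begin{lemma}\label{l:polygon}
Any two points $x,y\in E$ are the ends of a finite sequence in $\Gamma$ whose consecutive pairs are served and whose consecutive distances sum to at most $(1+Cw^2)d(x,y)$.
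\end{lemma}

\begin{proof}
Choose the scale $t_0$ with $t_0\leq d(x,y)<2t_0$. Starting with the single edge $(x,y)$, we modify a polygon in stages $t=t_0,t_0/2,\dots,t_*$. Each edge is either live or frozen. At the start of stage $t$, all live edges will have length in $(t/2,2t]$.

Let $(p,q)$ be a live edge at stage $t$. If a marked ball of scale $t$ contains $p$ and $q$, freeze the edge. Otherwise, keep it if $d(p,q)\leq t$. In the remaining case, choose $R\in\cB$ of scale $t$ with $d(z_R,p)\leq t$. This ball is unmarked, so $b(R)\leq w$ and $R$ is not a gap ball.

Let $L$ realize $b(R)$, let $v$ be its direction, and put $\xi=\langle\pi(\cdot),v\rangle$. On $\Gamma\cap R$, distances agree with differences of $\xi$ up to $O(\sqrt w\,t)$. Since there is no gap, $\Gamma\cap R$ has points at which $\xi$ is within $t/200$ of each trisection point of the interval between $\xi(p)$ and $\xi(q)$. Move these two points to nearest points of $\Delta_{t/128}$, and use them to divide the edge into three live edges. Their lengths lie in $(t/4,t]$. By two applications of Lemma \ref{l:three} along $L$, the length of the polygon grows by $O(b(R)^2t)$.

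At the end of each stage, erase loops so that the vertices are distinct. This creates no new edges. All vertices present during stage $t$ lie in $\Delta_{t/128}\cup\{x,y\}$, so each $R$ is used $O(1)$ times. All balls of scale $t_*$ are marked, so in the end every edge is frozen, and hence served.

It remains to bound the total growth. Let $B_0$ be a ball of scale $t_0$ with center within $t_0$ of $x$. If $B_0$ is marked, there is no growth, so assume that it is not. Every vertex descended from a live edge of stage $t'$ is within $t'+t'/2+\dots\leq2t'$ of an end of that edge. Hence a ball $R$ used at a stage $t<t_0$ has its center within $6t_0$ of $z_{B_0}$.

Suppose that this $R$ were protected at a scale $t'\in(t,t_0)$. Then both ends of the ancestor edge at stage $t'$ would be within $11t'$ of the center of a marked ball of scale $t'$. That edge would have been frozen, a contradiction. So $R$ contributes to $e(B_0)$. Stage $t_0$ itself adds $O(w^2t_0)$, and the total growth is $O(w^2t_0+e(B_0))=O(w^2t_0)$.
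\end{proof}

\begin{lemma}\label{l:length}
With the notation of Proposition \ref{p:main},
\[
\sum_{B\text{ marked}}\ \sum_{k<K}2^{-k}t_B\,n_k(B)\lesssim w^{-n}\ell.
\]
\end{lemma}

\begin{proof}
\emph{Balls that are not dense.} By \eqref{e:flat} and $n\geq3$, such a ball contributes
\[
O\big(t_B(w^{-1}+b(B)^{n-1}w^{-n})\big)=O\big(w^{-n}(w^2+b(B)^2)t_B\big).
\]
Those with $b(B)>w$ are handled by Theorem \ref{t:tst}. The others have scale $t_*$, are gap balls, or satisfy $w^2t_B<e(B)$. For them $\sum w^2t_B\lesssim\ell$, by the bound $t_*\#\Delta_{t_*}\lesssim\ell$, Lemma \ref{l:gap} and \eqref{e:marks}.

\emph{Dense balls.} We choose large constants $A$ and then $A'>A$ below, and put $a=1/(4A')$. By \eqref{e:flat} and \eqref{e:pack2}, level $k$ contributes $O(u_k^{-n}\ell\log^2(1/w))$. Summed over the levels with $2^k\geq w^{-a}$, this is $O(w^{-n}\ell)$.

Now fix $k$ with $2^k<w^{-a}$. For small $w$ we have $2^{-A'k}\geq w^{1/4}\geq C_2u_k^{n-2}$, so \eqref{e:pack1} is available at the thresholds $2^{-Ak}$ and $2^{-A'k}$. Write $m_B=m(B;w)$.

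Suppose first that $m_B\leq2^{-Ak}$. If $A$ is large, \eqref{e:pair} bounds the contribution of $B$ by $C2^{-k}w^{2-2n}t_Bm_B^{21/20}$. We have
\[
\sum_{B\text{ dense}}t_Bm_B^{21/20}\lesssim w^{n-2}\ell.
\]
Indeed, the balls with $m_B\geq C_2w^{n-2}$ are summed dyadically using \eqref{e:pack1}. For the others $m_B^{21/20}\lesssim w^{n-2}w^{1/20}$, and \eqref{e:pack2} applies. So this case contributes $O(2^{-k}w^{-n}\ell)$.

Suppose next that $m_B>2^{-Ak}$, and use \eqref{e:linear}. Each $B'$ occurs there for $O(1)$ balls $B$. By \eqref{e:pack1}, the terms with $m(B';u_k)\geq2^{-A'k}$ contribute in total
\[
O\big(u_k^{2-2n}(k+1)^2u_k^{n-2}\ell\big)=O\big((k+1)^22^{-nk/4}w^{-n}\ell\big).
\]
For each $B$, the remaining terms contribute $O(w^{2-2n}2^{Ck}2^{-A'k}t_B)$, by doubling. By \eqref{e:pack1}, the sum of $t_B$ over $m_B>2^{-Ak}$ is $O((k+1)2^{Ak}w^{n-2}\ell)$. With $A'=A+C+1$, these terms therefore contribute $O((k+1)2^{-k}w^{-n}\ell)$.

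All three bounds are summable in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Take the segments of Proposition \ref{p:main} for all marked balls. For each pair of points of $E$, fix a sequence as in Lemma \ref{l:polygon}. Let $F\subset\Gamma$ be the finite set consisting of the points of these sequences and the nearby points of $\Gamma$ that Proposition \ref{p:main} provides for their consecutive pairs. Add the graph of Theorem \ref{t:go} for $F$. By Lemma \ref{l:length}, the total length is $O(w^{-n}\ell)$.

Each consecutive pair $p,q$ is served, so it is now joined by a path of length at most $(1+Cw^2)d(p,q)$. We have therefore built a $C'w^2$-network for $E$. Taking $w=c\sqrt\epsilon$ proves the statement about finite sets.

Now let $E_j$ be increasing finite sets with dense union in $\Gamma$, and let $N_j$ be the corresponding networks, which we may take to be connected. A subsequence of the continua $\Gamma\cup N_j$ converges in the Hausdorff distance to a continuum $\Gamma_\epsilon\supset\Gamma$. Go{\l}\k{a}b's theorem says that $\cH^1$ is lower semicontinuous under Hausdorff convergence of continua \cite{AT}. So \eqref{e:main} holds, and $\Gamma_\epsilon$, being a continuum of finite length, is a rectifiable curve. By the Arzel\`a--Ascoli theorem it is an $\epsilon$-network for $\Gamma$.
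\end{proof}

\section{The lower bound}

We prove Theorem \ref{t:B}. We may assume that $w=\sqrt\epsilon$ is small. Choose coordinates $(x,y,z)$ on $\H$ in which horizontal paths satisfy $dz=y\,dx$ and have length element $\sqrt{dx^2+dy^2}$. For a small constant $c$, let
\[
S=w\Z\cap[-c,c],\qquad E=\{0,1\}\times S\times S.
\]
Lines parallel to the $y$-axis are horizontal. So $E$ lies on $O(1/w)$ horizontal segments of bounded length, and hence on a curve $\Gamma$ of length $O(1/w)$.

Let $N$ be an $\epsilon$-network for $E$ of finite length, and define $M$ by $\cH^1(N)=w^{-4}/M$. Put $\Lambda=\log(1/w)$. It suffices to prove that for every integer $J\geq1$,
\begin{equation}\label{e:goal}
M\lesssim\Lambda^Cw^{-2^{-J}}.
\end{equation}
From now on constants may depend on $J$, and we assume that $M$ exceeds a large constant.

\subsection*{Nearly shortest paths}
Put $g(a)=a/\sqrt{1-a^2}$, and consider the model curves
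\[
y'=g(a(x)),\qquad z'=y,\qquad a(x)=a_0+\kappa x.
\]
To first order, $y(1)=y(0)+a_0+\kappa/2$ and $z(1)=z(0)+y(0)+a_0/2+\kappa/6$. By the inverse function theorem, each pair $P$ consisting of a site with $x=0$ and a site with $x=1$ is joined by a model curve with small parameters. The parameters depend on the sites in a bi-Lipschitz way. Write $a_P(x)$ and $\kappa_P$ for those of $P$. There are $\approx w^{-4}$ pairs, and $O(\sigma w^{-4})$ of them have $\kappa_P$ in a given interval of length $\sigma\geq w$.

For each $P$ fix a path in $N$ joining its sites, of length at most $1+w^2$ times their distance. Let $\psi$ be the angle of its projected velocity, and let $\psi_0=\arcsin a_P(x)$. Along horizontal paths $a_P\,dy=d(a_Py-\kappa_Pz)$. Therefore
\[
\int\cos(\psi-\psi_0)\,ds=\int\Big(\sqrt{1-a_P^2}\,dx+a_P\,dy\Big)
\]
depends only on the endpoints. It equals the length of the model curve, which is thus a shortest path. It follows that $\int(1-\cos(\psi-\psi_0))\,ds\lesssim w^2$. Taking $\psi-\psi_0\in[-\pi,\pi]$, we get $\int|\psi-\psi_0|\,ds\lesssim w$.

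For $x\in[0,1]$, let $(x,Y_P(x),Z_P(x))$ be the first point of the path with first coordinate $x$. Let $\nu_P$ be the image of the measure $|\psi-\psi_0|\,ds$ under the running maximum of the first coordinate. Call $x_1\in[0,1]$ \emph{good} for $P$ if $\nu_P([x_1-r,x_1+r])\leq Cwr$ for all $r>0$. By the maximal inequality, the good points have measure at least $1/2$ if $C$ is large.

Along the path we have $|dy-g(a_P)\,dx|\lesssim|\psi-\psi_0|\,ds$. The part of the path between the first visits to $x_1$ and $x$ has length $O(|x-x_1|+\nu_P([x_1,x]))$. Integrating twice, we find that if $x_1$ is good then for all $x\in[0,1]$,
\begin{equation}\label{e:predict}
\begin{aligned}
Y_P(x)&=Y_P(x_1)+\int_{x_1}^xg(a_P(s))\,ds+O(w|x-x_1|),\\
Z_P(x)&=Z_P(x_1)+(x-x_1)Y_P(x_1)+\int_{x_1}^x(x-s)g(a_P(s))\,ds+O(w|x-x_1|^2).
\end{aligned}
\end{equation}
The same computation from $x_1=0$ shows that $Y_P$ and $Z_P$ stay within $O(w)$ of the model curve. Consequently, for any $x$,
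\begin{equation}\label{e:determine}
\text{$\kappa_P$ and $(a_P,Y_P,Z_P)(x)$, known up to $O(w)$, determine $P$ up to $O(1)$ choices.}
\end{equation}

Suppose that $x$ is good for $P$ and $Q$ and is a non-isolated point of $\{Y_P=Y_Q\}$. Then \eqref{e:predict} gives $|a_P(x)-a_Q(x)|\lesssim w$. We discard the countably many $x$ that are isolated in one of these sets. We say that $P$ \emph{uses} the point $(x,Y_P(x),Z_P(x))$ if $x$ is good for $P$. Pairs that use the same point then have values of $a(x)$ within $O(w)$ of each other. By \eqref{e:determine}, only $O(1)$ of them have curvature in a given interval of length $w$.

\subsection*{Pigeonholing}
Let $n(p)$ be the number of pairs using $p\in N$, and let $N_x$ be the slice of $N$ with first coordinate $x$. We have
\[
\int\sum_{p\in N_x}n(p)\,dx\gtrsim w^{-4},\qquad\int\#N_x\,dx\leq\cH^1(N)=w^{-4}/M.
\]
So the first inequality remains true for the points with $n(p)\gtrsim M$.

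Call two dyadic intervals $A,A'$ of equal length $\sigma\geq w$ \emph{related} if they are disjoint and not adjacent, but have adjacent parents. Any two numbers at distance at least $4w$ lie in related intervals. Let $n_A(p)$ count the users of $p$ with curvature in $A$. If $n(p)\gtrsim M$, then $\sum n_A(p)n_{A'}(p)\gtrsim n(p)^2$, summed over related intervals. There are $O(\Lambda)$ values of $\sigma$, and for each of them $\sum\max(n_A,n_{A'})\lesssim n(p)$. Hence some related $A,A'$ satisfy $\min(n_A(p),n_{A'}(p))\gtrsim n(p)/\Lambda$.

Now pigeonhole over $\sigma$, over the dyadic size of this minimum, and over the $O(1/\sigma)$ choices of $A,A'$. We obtain related $A,A'$ and an integer $M'\gtrsim M/\Lambda$ such that
\[
M'\int\#\{p\in N_x:\ n_A(p),n_{A'}(p)\geq M'\}\,dx\gtrsim\Lambda^{-3}\sigma w^{-4}.
\]
Put $\delta=w/\sigma$, and note that $M'\lesssim1/\delta$. By averaging, choose a translate of $\delta\Z$, avoiding the discarded values, over which the sum of the integrand is at least $1/\delta$ times the integral.

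At each point $p$ counted in that sum, match $M'$ users $P$ with $\kappa_P\in A$ to $M'$ users $Q$ with $\kappa_Q\in A'$. Let $\Omega$ be the resulting set of triples $(x,P,Q)$. For a given $x$, each $P$ and each $Q$ occurs at most once, and
\begin{equation}\label{e:Omega}
\#\Omega\gtrsim\Lambda^{-3}\sigma w^{-4}\delta^{-1}.
\end{equation}

For $0\leq j\leq J$ put $r_j=\delta^{1-2^{-j}}$. Then $r_0=1$ and $r_{j-1}=r_j^2/\delta$. Divide $[0,1]$ into \emph{$j$-windows} of length $r_j$, the last possibly shorter. For each $j$ we partition $\Omega$ in three ways:
\begin{itemize}
\item[(i)] by $P$ and the $j$-window containing $x$;
\item[(ii)] by $Q$ and the $j$-window containing $x$;
\item[(iii)] by $x$ and the box containing $(a_P,Y_P,Z_P)(x)$ in a grid with sides $w$, $wr_j$, $wr_j^2$.
\end{itemize}
We call the classes of type (iii) \emph{$j$-cells}.

There is a subset $\Omega^*$ with $\#\Omega^*\geq\Lambda^{-C}\#\Omega$ in which, for each partition, the sizes of the nonempty classes differ by a factor at most $\Lambda^C$. To obtain it, first keep the elements whose class sizes in $\Omega$ lie in the most popular tuple of dyadic ranges. Then repeatedly delete any class that retains less than a fraction $\Lambda^{-C}$ of its original size. For large $C$ this removes at most half of the elements kept.

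From now on all classes are taken in $\Omega^*$. Let $\mu_j$ be the largest size of a $j$-cell. There are $O(\sigma w^{-4}/r_j)$ classes of types (i) and (ii). So by \eqref{e:Omega} there is $\lambda=\Lambda^{-C}$ such that every nonempty class of these types has at least $\lambda r_j/\delta$ elements, and every nonempty $j$-cell has at least $\lambda\mu_j$ elements.

The $M'$ triples matched at one point fall into $O(1)$ $J$-cells. Together with \eqref{e:determine}, this gives
\begin{equation}\label{e:ends}
\mu_J\gtrsim\Lambda^{-C}M',\qquad\mu_0\lesssim1/\delta.
\end{equation}
If $\lambda r_J/\delta<4$, then $1/\delta\lesssim\Lambda^C$, and \eqref{e:goal} follows from $M'\lesssim1/\delta$. So we assume $\lambda r_J/\delta\geq4$.

\subsection*{Switching twice}
\begin{lemma}\label{l:switch}
For $1\leq j\leq J$ we have $\mu_{j-1}\gtrsim\lambda^8(r_j/\delta)\mu_j$.
\end{lemma}

\begin{proof}
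Write $r=r_j$, so that $\delta\leq r\leq\sqrt\delta$. Fix a pair $P_0$ and a $j$-window $I$ whose class of type (i) is nonempty. Make three successive choices in $\Omega^*$:
\begin{itemize}
\item a triple $(x_1,P_0,Q)$ with $x_1\in I$;
\item a triple $(x_2,P_1,Q)$ with $x_2\in I$ and $|x_2-x_1|\geq\lambda r/10$;
\item a triple $(x_2,P_2,Q')$ in the same $j$-cell as the previous one.
\end{itemize}
This produces $\gtrsim\lambda^3(r/\delta)^2\mu_j$ distinct chains $(x_1,x_2,P_2)$.

Put $\omega_1=\kappa_Q-\kappa_{P_0}$ and $\omega_2=\kappa_{P_2}-\kappa_Q$, so that $\sigma\leq|\omega_i|\leq4\sigma$. Fix $x_*\in I$ and let $G=g'(a_{P_0}(x_*))\approx1$. On $I$ we have $a_Q-a_{P_0}=\omega_1(x-x_1)+O(w)$. Since $\sigma r^2\leq w$, it follows that
\[
g(a_Q)-g(a_{P_0})=G\omega_1(x-x_1)+O(w).
\]
The same holds for $P_2$ and $Q$, with $\omega_2$ and $x_2$. At $x_1$, the pairs $P_0$ and $Q$ have the same values of $Y$ and $Z$. At $x_2$, those of $Q$ and $P_2$ differ by at most $wr$ and $wr^2$. Applying \eqref{e:predict} at $x_1$ and at $x_2$ and adding, we get for all $x\in I$
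\begin{equation}\label{e:moments}
\begin{aligned}
\kappa_{P_2}-\kappa_{P_0}&=\textstyle\sum_i\omega_i,\\
(a_{P_2}-a_{P_0})(x)&=\textstyle\sum_i\omega_i(x-x_i)+O(w),\\
(Y_{P_2}-Y_{P_0})(x)&=\textstyle\frac G2\sum_i\omega_i(x-x_i)^2+O(wr),\\
(Z_{P_2}-Z_{P_0})(x)&=\textstyle\frac G6\sum_i\omega_i(x-x_i)^3+O(wr^2).
\end{aligned}
\end{equation}

Put $u_i=(x_*-x_i)/r$. By \eqref{e:moments} at $x_*$, the pair $P_2$ determines the four moments $\sum_i(\omega_i/\sigma)u_i^k$, $0\leq k\leq3$, up to $O(\delta/r)$. As in Prony's method, four moments locate two atoms. Indeed, suppose that another chain with the same $P_2$ has nodes $u_1',u_2'$. Testing both sets of moments against the cubic $(u-u_1')(u-u_2')(u-u_2)$ gives
\[
|u_1-u_1'|\,|u_1-u_2'|\,|u_1-u_2|\lesssim\delta/r.
\]
Both $|u_1-u_2|$ and $|u_1'-u_2'|$ are at least $\lambda/10$. So $x_1$ is within $O(\lambda^{-2}\delta)$ of $x_1'$ or $x_2'$, and by symmetry so is $x_2$. The $x_i$ lie in a translate of $\delta\Z$, so each $P_2$ occurs in $O(\lambda^{-4})$ chains.

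Hence there are $\gtrsim\lambda^7(r/\delta)^2\mu_j$ distinct pairs $P_2$. Each belongs to at least $\lambda r/\delta$ triples of $\Omega^*$ with $x\in I$. This gives $\gtrsim\lambda^8(r/\delta)^3\mu_j$ triples in all.

On the other hand, by \eqref{e:moments}, the values of $a$, $Y$, $Z$ for these triples differ from those of $P_0$ by at most constant multiples of
\[
\sigma r=w\,r/\delta,\qquad\sigma r^2=wr_{j-1},\qquad\sigma r^3\leq wr_{j-1}^2.
\]
There are $O(r/\delta)$ values of $x$ in $I$. So all these triples lie in $O((r/\delta)^2)$ of the $(j-1)$-cells, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
We have $\prod_{j=1}^J(r_j/\delta)=\delta^{-1+2^{-J}}$. So Lemma \ref{l:switch} and \eqref{e:ends} give $M'\lesssim\Lambda^C\delta^{-2^{-J}}$. Since $\delta\geq w$ and $M\lesssim\Lambda M'$, this is \eqref{e:goal}. Therefore
\[
\cH^1(N)\gtrsim\Lambda^{-C}w^{-4+2^{-J}}\gtrsim\Lambda^{-C}w^{-3+2^{-J}}\cH^1(\Gamma).
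\]
As $w=\sqrt\epsilon$, it remains to choose $J$ with $2^{-J}<\zeta$.
\end{proof}

\begin{thebibliography}{LeS2}

\bibitem[AT]{AT} L. Ambrosio and P. Tilli, \emph{Topics on analysis in metric spaces}, Oxford University Press, 2004.

\bibitem[AS]{AS} J. Azzam and R. Schul, \emph{How to take shortcuts in Euclidean space: making a set into a short quasi-convex set}, Proc. Lond. Math. Soc. 105 (2012).

\bibitem[BT]{BT} S. Bhore and C. D. T\'oth, \emph{Euclidean Steiner spanners: light and sparse}, SIAM J. Discrete Math. 36 (2022).

\bibitem[BLW]{BLW} G. Borradaile, H. Le and C. Wulff-Nilsen, \emph{Greedy spanners are optimal in doubling metrics}, Proc. SODA 2019.

\bibitem[Ch]{Ch} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998).

\bibitem[FFP]{FFP} F. Ferrari, B. Franchi and H. Pajot, \emph{The geometric traveling salesman problem in the Heisenberg group}, Rev. Mat. Iberoam. 23 (2007).

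\bibitem[Go]{Go} L.-A. Gottlieb, \emph{A light metric spanner}, Proc. FOCS 2015.

\bibitem[Jo]{Jones} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990).

\bibitem[KK]{KK} C. Kenyon and R. Kenyon, \emph{How to take short cuts}, Discrete Comput. Geom. 8 (1992).

\bibitem[LeS1]{LeS1} H. Le and S. Solomon, \emph{Truly optimal Euclidean spanners}, Proc. FOCS 2019.

\bibitem[LeS2]{LeS2} H. Le and S. Solomon, \emph{A unified framework for light spanners}, Proc. STOC 2023.

\bibitem[Li]{Li} S. Li, \emph{Stratified $\beta$-numbers and traveling salesman in Carnot groups}, J. Lond. Math. Soc. 106 (2022); arXiv:1902.03268.

\bibitem[LS1]{LS1} S. Li and R. Schul, \emph{The traveling salesman problem in the Heisenberg group: upper bounding curvature}, Trans. Amer. Math. Soc. 368 (2016); arXiv:1307.0050.

\bibitem[LS2]{LS2} S. Li and R. Schul, \emph{An upper bound for the length of a traveling salesman path in the Heisenberg group}, Rev. Mat. Iberoam. 32 (2016); arXiv:1403.3951.

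\bibitem[Mo]{Mo} R. Montgomery, \emph{A tour of subriemannian geometries, their geodesics and applications}, Amer. Math. Soc., 2002.

\bibitem[Ok]{Ok} K. Okikiolu, \emph{Characterization of subsets of rectifiable curves in $\R^n$}, J. London Math. Soc. 46 (1992).

\bibitem[So]{So} S. Solomon, \emph{Euclidean Steiner shallow-light trees}, J. Comput. Geom. 6 (2015).

\bibitem[Wo]{Wo} T. Wolff, \emph{A Kakeya-type problem for circles}, Amer. J. Math. 119 (1997).

\end{thebibliography}

\end{document}
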